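\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[a4paper]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\qx}{\langle q_x\rangle}
\newcommand{\un}[1]{\underline{#1}}
\DeclareMathOperator{\Ai}{Ai}

\title{Small-time global controllability of the Korteweg--de Vries equation\\ without control at the right endpoint}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the equation $y_t+y_x+yy_x+y_{xxx}=u(t)$ on $[0,L]$ with $y(t,L)=y_x(t,L)=0$. The controls are the space-independent force $u(t)$ and the boundary value $y(t,0)=v(t)$. We prove that every state of $L^2(0,L)$ can be driven to rest in any positive time, which answers a question of Robin. It can also be driven onto any trajectory, and arbitrarily close to any state. Without the force $u$, we show that small-time global null controllability fails. The proof combines oscillating controls, a fast soliton and a self-similar solution of Painlev\'e type.
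\end{abstract}
\tableofcontents

\section{Introduction}
\subsection{Description of the system}
Let $L,T>0$. This paper deals with the Korteweg--de Vries (KdV) equation
\begin{equation}\label{K}\tag{$K$}
\left\{\begin{array}{ll}
y_t+y_x+yy_x+y_{xxx}=u(t)\quad&\text{on }(0,T)\times(0,L),\\
y(t,0)=v(t)&\text{on }(0,T),\\
y(t,L)=y_x(t,L)=0&\text{on }(0,T),\\
y(0,x)=y_0(x)&\text{on }(0,L).
\end{array}\right.
\end{equation}
The two scalar functions $u$ and $v$ are the controls, and nothing acts at the right endpoint. We ask whether an initial state of any size can be brought to rest, however small $T$ is.

\subsection{Motivation and existing results}
To control a large state in a short time, one usually flushes it out of the domain with a much larger flow, following Coron's return method \cite{Cor07}. If part of the boundary is uncontrolled, this flow leaves a layer there, which must then be removed. This difficulty is at the heart of J.-L.~Lions' problem for the Navier--Stokes equations, see \cite{CMS20}. One-dimensional models with a pressure-like force $u(t)$ isolate it. For the viscous Burgers equation, boundary controls alone do not give small-time global null controllability \cite{GI07}. Chapouly \cite{Cha09b} obtained it with $u$ and controls at both ends. Marbach \cite{Mar14} removed the right control, and Robin \cite{Rob22} extended this result to the nonlinearities $\gamma|y|^{\gamma-1}y_x$ with $\gamma>3/2$.

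For KdV, the boundary control theory started by Rosier \cite{Ros97} is mostly local; see the surveys \cite{RZ09,Cer14}. Rosier \cite{Ros04} and Glass and Guerrero \cite{GG08} proved local exact controllability to trajectories with $v$ alone. On the circle, Laurent, Rosier and Zhang \cite{LRZ10} controlled large states in a time which depends on their size. The result closest to ours is due to Chapouly \cite{Cha09a}. She proved small-time global exact controllability to trajectories with the three controls $u$, $v$ and $y(t,L)$, and global exact controllability with $y_x(t,L)$ as a fourth one. Robin \cite[Section 6.1]{Rob22} asked whether small-time global null controllability still holds without the control $y(t,L)$, allowing a control on $y_x(t,L)$ if needed.

We answer this question positively, with no control on the derivative. The strategy used for Burgers' equation does not apply. There is no comparison principle, and no energy is lost at $x=L$. Moreover, a KdV layer of height $\theta$ has width $\theta^{-1/2}$, so its first moment is not small. This corresponds to the value $\gamma=3/2$ excluded in \cite{Rob22}.

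Our tools come from the integrability of KdV: the Lax pair \cite{Lax68}, the Miura map \cite{Miu68}, the binary Darboux transformation \cite{MS91}, and the self-similar solution built on the Hastings--McLeod function \cite{Rosa78,HM80}. Solitons on a linear background correspond to those of the cylindrical KdV equation \cite{CD78,Hir79}. Solitons were used as control trajectories by Gagnon \cite{Gag16}, for a Lagrangian problem. Oscillating controls were suggested for Burgers-type equations in \cite{Rob22}. Here they produce a quadratic boundary effect of fixed sign, akin to steady streaming in fluids and to the quadratic drifts of \cite{CKN,Ngu23}.

\subsection{Statement of the main results}
We write $\|\cdot\|$ for the norm of $L^2(0,L)$ and set $\B=C([0,T];L^2(0,L))\cap L^2(0,T;H^1(0,L))$, with the same notation on other time intervals. It is convenient to consider the more general system
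\begin{equation}\label{Kh}\tag{$K_h$}
y_t+y_x+yy_x+y_{xxx}=u(t),\qquad y(t,0)=v(t),\quad y(t,L)=0,\quad y_x(t,L)=h(t).
\end{equation}
A \emph{trajectory} is a solution $y\in\B$ with $u\in L^\infty(0,T)$, $v\in H^{1/3}(0,T)$ and $h\in L^2(0,T)$. It is uniquely determined by $(y_0,u,v,h)$, and trajectories can be concatenated. The standard facts we use about them are gathered in Appendix~\ref{ap:wp}. A state is \emph{reachable} if some trajectory ends at it.

\begin{theorem}\label{th:main}
Let $L,T>0$ and $y_0\in L^2(0,L)$. The following properties hold for \eqref{K}.
\begin{enumerate}
\item There exist $u\in C_c^\infty(0,T)$ and $v\in H^{1/3}(0,T)$ which steer $y_0$ to $0$ in time $T$.
\item The states reachable from $y_0$ at time $T$ are dense in $L^2(0,L)$.
\item For every trajectory $\hat y$ of \eqref{K}, with any initial state, $\hat y(T)$ is reachable from $y_0$ at time $T$.
\end{enumerate}
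\end{theorem}

The right Dirichlet control can be removed from the second result of \cite{Cha09a} as well.

\begin{corollary}\label{cor:exact}
For all $L,T>0$ and $y_0,y_1\in L^2(0,L)$, some trajectory of \eqref{Kh} satisfies $y(0)=y_0$ and $y(T)=y_1$.
\end{corollary}

The force $u$ cannot be removed from Theorem~\ref{th:main}. Rosier \cite{Ros04} found that a wavemaker at the left end cannot reach all large states. The next result concerns the null state and gives an explicit time.

\begin{theorem}\label{th:neg}
Let
\[
0<T<T_L:=\frac1{L^4}\int_0^Lx^4\sin^2\Big(\frac{L-x}2\Big)dx,\qquad M>\frac{3L}{10(T_L-T)} .
\]
For \eqref{K} with $u=0$, the null state is not in the closure of the set reachable at time $T$ from the constant state $y_0=M$.
\end{theorem}

We call a trajectory of \eqref{Kh} \emph{relaxed} if $h\le0$. The proof of Theorem~\ref{th:main} goes as follows.
\begin{itemize}
\item Relaxation: fast oscillations of $u$ imitate any datum $h\le0$. It is then enough to build relaxed trajectories. We obtain them by watching solutions on the line through a moving window.
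\item Soliton stage: a fast soliton catches the right end of the window. It carries the window away from the initial state, onto a linear profile.
\item Compression stage, first part: this profile steepens, and the soliton dissolves in it.
\item Compression stage, second part: the profile collapses into the right endpoint, while the target enters from the left.
\item Passive stage: the remaining oscillations leave the interval.
\item Local stage: a local result turns approximate controllability into exact controllability.
\end{itemize}

\subsection{Preliminaries}
\subsubsection{Moving windows}
On the line we use the normalization
\begin{equation}\label{kdv}
q_t-6qq_x+q_{xxx}=0.
\end{equation}
A \emph{wall} for a smooth solution $q$ is a solution of $\dot X=-6q(t,X)-1$. Given a wall, a direct computation shows that
\[
y[q,X](t,x):=6\big(q(t,X(t))-q(t,X(t)+x-L)\big),\qquad x\in[0,L],
\]
is a trajectory of \eqref{Kh} with $u=6\frac{d}{dt}q(t,X(t))$ and $h=-6q_x(t,X(t))$. We call the wall \emph{admissible} if $q_x(t,X(t))>0$ at all times. The trajectory is then relaxed.

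\subsubsection{The Darboux transformation}
For $\lambda\in\R$, set $Q=q-\lambda$, $\mathcal L=\partial_x^2-Q$ and $\mathcal D=\partial_t-(2q+4\lambda)\partial_x+q_x$. Equation \eqref{kdv} gives the Lax identity
\begin{equation}\label{lax}
\mathcal L\mathcal D=(\mathcal D-4q_x)\mathcal L .
\end{equation}
If $\mathcal Lf=\mathcal Df=0$, then
\begin{equation}\label{cons}
(f^2)_t=\big(4f_x^2+(8\lambda-2q)f^2\big)_x,\qquad (f_x^2-Qf^2)_x=-q_xf^2 .
\end{equation}

A \emph{background} is a smooth solution of \eqref{kdv} on the line with the following properties, locally uniformly in time: $q_x$ is bounded, $q\to+\infty$ as $x\to+\infty$, and all derivatives of $q$ grow at most polynomially in $x$.

For a background and any $\lambda$, there is a smooth nonzero solution of $\mathcal Lf=\mathcal Df=0$ which decays exponentially, with its derivatives, as $x\to+\infty$. It is unique up to a constant factor. Indeed, let $f^0(t,\cdot)$ be the decaying solution of $\mathcal Lf^0=0$, normalized at a point beyond which $Q\ge1$. By \eqref{lax}, $\mathcal Df^0$ is another decaying solution, so $\mathcal Df^0=c(t)f^0$. We take $f=e^{-\int c}f^0$. We then define
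\[
I=\int_x^\infty f^2,\qquad \phi=\frac{f^2}{1+I},\qquad P=-\phi_x=\partial_x^2\log(1+I),\qquad \tilde q=q-2P .
\]
At points where $f\ne0$, we also use
\[
m=-\frac{f_x}f,\qquad J=\frac I{f^2},\qquad \mu=2mJ,\qquad \beta=\frac I{1+I},\qquad \qx=\frac1I\int_x^\infty q_xf^2 .
\]
One may think of $\tilde q$ as $q$ with one soliton added, whose front is the region where $\beta$ is small.

\begin{lemma}\label{lem:darboux}
The function $\tilde q$ solves \eqref{kdv}. Where $f\ne0$,
\begin{gather}
m_x=m^2-Q=\qx J,\qquad J_x=\mu-1,\qquad P=\beta(\mu-\beta)J^{-2},\label{mJ}\\
\tilde q_x=q_x-4\beta\qx+2\beta(\mu-\beta)(\mu-2\beta)J^{-3},\label{slope}\\
J\,\partial_x\log I=-1,\qquad J\,\partial_t\log I=-4m^2+2q-8\lambda,\label{logI}
\end{gather}
and, along a wall $X$ for $\tilde q$,
\begin{equation}\label{ride}
\frac d{dt}\log I(t,X(t))=\frac{\mu^2-12\beta(\mu-\beta)+J^2}{J^3}-8\qx .
\end{equation}
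If $Q\ge a^2$ on $[x,\infty)$ for some $a\ge0$, then $f\ne0$, $m\ge a$ and $\mu\ge2/3$ there. If $q_x\ge0$ and $f\ne0$ on $[x,\infty)$, then $\mu\le1$ there.
\end{lemma}

\begin{proof}
Integrating \eqref{cons} on $(x,\infty)$ gives the formula for $\partial_t\log I$ and the equality $m^2-Q=\qx J$. The rest of \eqref{mJ} and \eqref{logI} follows from the definitions, since $\phi=\beta/J$ and $\phi_x=\phi^2-2m\phi$. Next, $\phi_{xx}=2(\phi-m)\phi_x-2m_x\phi$ gives \eqref{slope}. We also find
\begin{align*}
\phi_{xxx}&=6\phi_x^2+4Q\phi_x-4m_x\phi^2+2q_x\phi,\\
\phi_t&=-2\big((2q+4\lambda)m+q_x\big)\phi+(4m^2-2q+8\lambda)\phi^2 .
\end{align*}
Hence $\phi_t+\phi_{xxx}-6q\phi_x-6\phi_x^2=0$ where $f\ne0$, and everywhere by continuity. Differentiating in $x$ shows that $q+2\phi_x$ solves \eqref{kdv}. Formula \eqref{ride} follows from \eqref{logI}, \eqref{mJ} and $\dot X=-6q+12P-1$.

Assume $Q\ge a^2$ on $[x,\infty)$ and, say, $f>0$ near $+\infty$. As long as $f>0$, the function $e^{-ax}(f_x+af)$ is nondecreasing, and it vanishes at infinity. So $f>0$ and $m\ge a$ on $[x,\infty)$. Moreover
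\[
\mu_x=2m_xJ+2m(\mu-1)\le m(3\mu-2).
\]
Since $\int^\infty m=\infty$, a value $\mu<2/3$ would force $\mu$ to become negative further right, which is impossible. Finally, if $q_x\ge0$, then $m$ is nondecreasing by \eqref{mJ}. Thus $J(x)=\int_x^\infty\exp(-2\int_x^{x'}m)\,dx'\le1/(2m(x))$ whenever $m(x)>0$.
\end{proof}

\subsubsection{Study of the self-similar state}
The Hastings--McLeod solution of $\mathsf u''=x\mathsf u+2\mathsf u^3$ satisfies $\mathsf u>0$ and $\mathsf u'<0$ on $\R$ \cite{HM80}. It obeys $\mathsf u\sim\Ai(x)$ at $+\infty$ and $\mathsf u=\sqrt{-x/2}\,(1+O(|x|^{-3/2}))$ at $-\infty$. Both relations hold in complex sectors around the real half-axes \cite[Chapter 11]{FIKN06}, so they can be differentiated. We set
\[
p(\zeta)=2^{1/3}\mathsf u(-2^{1/3}\zeta),\qquad V=p'+p^2,\qquad Y=V-\zeta .
\]
Then $p''=2p^3-2\zeta p$. For $t<0$ we always write
\[
\tau=-t,\qquad \ell=(6\tau)^{1/3},\qquad q^*(t,x)=\ell^{-2}V(x/\ell).
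\]
Note that $\dot\ell=-2\ell^{-2}$. The function $q^*$ is close to $0$ on the left and to the \emph{ramp} $x/(6\tau)$ on the right. The ramp is itself a solution of \eqref{kdv}.

\begin{lemma}\label{lem:profile}
\leavevmode
\begin{enumerate}
\item We have $V>\max(0,\zeta)$, $0<V'<1$, and $Y^{(j)}=O(\zeta^{-1/2-j})$ at $+\infty$ for all $j\ge0$. At $-\infty$, $V$ and its derivatives decay faster than any power, and $V/V'$ is bounded.
\item The function $q^*$ is a background. Extended by $0$ at $t=0$, it is smooth on
\[
\Omega=\{t<0\}\cup\{t=0,\ x<0\}.
\]
\item Every solution of $\dot X=-6q^*(t,X)$ starting at a negative time stays in $\Omega$ up to $t=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The asymptotic statements follow from those of $\mathsf u$, and $V>0$ because $p'>0$. The equation of $p$ gives $V'=2pY$, that is $Y'=2pY-1$. Hence $Y(\zeta)=\int_\zeta^\infty\exp(-2\int_\zeta^{\zeta'}p)\,d\zeta'$. As $p$ is increasing, $0<Y<1/(2p)$, which proves the first point.

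The function $w=\ell^{-1}p(x/\ell)$ solves $w_t-6w^2w_x+w_{xxx}=0$. So its Miura transform $q^*=w_x+w^2$ solves \eqref{kdv}, and the second point follows from the first.

For the last point, $\zeta=X/\ell$ satisfies $\ell^3\dot\zeta=2\zeta-6V(\zeta)\le-4V(0)$ while $\zeta\ge0$. Since $\ell^{-3}$ is not integrable at $t=0$, $X$ becomes negative at a negative time. It then keeps decreasing, with bounded speed.
\end{proof}

We shall transform $q^*$ with $\lambda=k^2$ and $k$ large. The natural variables are
\begin{equation}\label{svar}
\Lambda=k^2\ell^2,\qquad s=\frac{x-6\tau k^2}{\ell},\qquad\text{in which}\qquad \ell^2Q=s+Y(s+\Lambda).
\end{equation}
The quantities $\ell m$, $J/\ell$ and $\mu$ depend only on $(s,\Lambda)$.

\begin{lemma}\label{lem:airy}
As $\Lambda\to\infty$, $J/\ell$ converges to $\Ai(s)^{-2}\int_s^\infty\Ai^2$ in $C^\infty_{\rm loc}([-1,\infty))$. There exist $s_0\in(0,1)$, $\Lambda_0>1$ and $\tau_*>0$ such that, for $s\ge-s_0$, $\Lambda\ge\Lambda_0$ and $\tau\le\tau_*$, we have $f\ne0$, the ratio $J/\ell$ is bounded, and
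\begin{equation}\label{zone}
\tfrac12\le\mu\le1,\qquad J\le\tfrac12,\qquad \tfrac34\le\ell^3q^*_x\le1,\qquad 0<Y(s+\Lambda)\le\tfrac{s_0}3,\qquad \ell^2\le s_0 .
\end{equation}
\end{lemma}

\begin{proof}
The potential in \eqref{svar} tends to $s$ in $C^\infty_{\rm loc}$ and exceeds $1$ for $s\ge1$. Normalize $f$ to be $1$ at $s=1$. Lemma~\ref{lem:darboux} gives $0<f\le e^{1-s}$ for $s\ge1$. By compactness, $f$ tends to $\Ai/\Ai(1)$ in $C^\infty_{\rm loc}$ and in $L^2(1,\infty)$. This proves the convergence, since $\Ai>0$ on $[-1,\infty)$.

For $s\ge0$ we have $\mu\ge2/3$. By the convergence, $\mu\ge1/2$ on some fixed interval $[-s_0,0]$ when $\Lambda$ is large. Since $q^*_x>0$, we have $\mu\le1$. Thus $J/\ell$ is nonincreasing in $s$, hence bounded. The other inequalities follow from Lemma~\ref{lem:profile} for $\Lambda_0$ large and $\tau_*$ small.
\end{proof}

Given $t_1<0$ and $s_1>0$, we denote by $\tilde q_k$ the transform of $q^*$ with $\lambda=k^2$, where $f$ is normalized by $\beta=1/8$ at $(t,s)=(t_1,s_1)$.

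\section{Relaxation: a one-sided control of the derivative}

\begin{proposition}\label{prop:relax}
Let $\bar y$ be a relaxed trajectory on $[0,T]$. There are trajectories of \eqref{K}, with $u\in C_c^\infty(0,T)$, which start at $\bar y(0)$ and end at time $T$ arbitrarily close to $\bar y(T)$ in $L^2(0,L)$.
\end{proposition}

By continuous dependence, we may assume that the controls $\bar u,\bar v$ of $\bar y$ belong to $C_c^\infty(0,T)$ and that
\[
h=-18\sqrt3\,A^2,\qquad A\in C_c^\infty(0,T).
\]
Then $\bar y$ is smooth for $t>0$ and solves \eqref{K} for small $t$. Moving the initial time slightly, we may assume that $\bar y$ is smooth on $[0,T]\times[0,L]$.

\subsection{The Miura variable}
The oscillations will be large in the variable $y$, so we change unknown. For a function $U(t)$, set $\mathcal N_U(w)=w_t+w_{xxx}+(1+U-6w^2)w_x$. If $y=U-6(w_x+w^2)$, then
\begin{equation}\label{miura}
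y_t+y_x+yy_x+y_{xxx}-U'=-6(\partial_x+2w)\,\mathcal N_U(w).
\end{equation}
The conditions $y(t,L)=y_x(t,L)=0$ become
\begin{equation}\label{bcw}
w_x+w^2=U/6,\qquad w_{xx}+2ww_x=0\qquad\text{at }x=L .
\end{equation}

We first lift $\bar y$. Let $\bar U=6a^2+\int_0^t\bar u$ with $a$ large, and $q=(\bar U-\bar y)/6=a^2+O(1)$. When $w_x=q-w^2$, the equation $\mathcal N_{\bar U}(w)=0$ reads
\[
w_t=(1+\bar U-2q)(w^2-q)+2q_xw-q_{xx}.
\]
Solve this equation on $x=0$, backward from $w(T,0)=a$. Then solve $w_x=q-w^2$ from $x=0$ to $x=L$. For large $a$, both steps preserve the interval $[a/2,2a]$. We obtain a smooth $\bar w$ with $\bar y=\bar U-6(\bar w_x+\bar w^2)$, and \eqref{miura} gives $\mathcal N_{\bar U}(\bar w)=0$ on the whole rectangle. At $x=L$,
\[
\bar w_x+\bar w^2=\bar U/6,\qquad \bar w_{xx}+2\bar w\bar w_x=3\sqrt3A^2 .
\]
We extend $\bar w$ smoothly outside $[0,L]$.

\subsection{The control strategy}
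Let $N$ be large, $\xi=x-L$ and $\vartheta=N^3t$. Constants in this section do not depend on $N$. Define
\begin{align*}
W&=N^{-1/2}A\operatorname{Re}\Big[e^{i\vartheta}\Big(e^{iN\xi}+e^{i\pi/3}\exp\big(e^{-i\pi/6}N\xi\big)\Big)\Big],\\
Z&=2\sqrt3\,N^{-3/2}A\,\bar w(t,L)\cos(\vartheta+N\xi+\tfrac\pi3)-12\cdot2^{-2/3}N^{-2}A^2\sin(2\vartheta+2^{1/3}N\xi),\\
\omega&=6\sqrt3\,N^{-5/2}A\sin(\vartheta+\tfrac\pi3).
\end{align*}
We take $U=\bar U+\omega'$, so that $u=U'\in C_c^\infty(0,T)$, and
\[
w^a(t,x)=(\bar w+W+Z)(t,x-\omega(t)).
\]
Then $\mathcal N_U(w^a)$ is the value of $\mathcal N_{\bar U}(\bar w+W+Z)$ at $(t,x-\omega)$. Apart from their slowly varying amplitudes, $W$ and $Z$ are annihilated by $\partial_t+\partial_x^3$. The terms of $\mathcal N_{\bar U}$ of order one in $x$ are in divergence form, and $W+Z=O(N^{-1/2})$. Therefore
\[
\mathcal N_U(w^a)=G_x,\qquad \|G\|_{L^\infty}\le CN^{-1/2}.
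\]
At $x=L$ we have $W_{xx}=0$ and
\begin{gather*}
W=\sqrt3N^{-1/2}A\cos(\vartheta+\tfrac\pi6),\qquad W_x=\sqrt3N^{1/2}A\cos(\vartheta+\tfrac\pi3),\\
W_{xxx}=\sqrt3N^{5/2}A\sin(\vartheta+\tfrac\pi6),\qquad Z_{xx}=12A^2\sin2\vartheta-2\bar wW_x .
\end{gather*}
In particular, $\omega'=6W_x+O(N^{-5/2})$ and
\[
2WW_x-\omega W_{xxx}=-3\sqrt3A^2-12A^2\sin2\vartheta .
\]
The mean value of this last term imposes the sign of $h$. Taylor's formula now gives, at $x=L$,
\begin{align*}
w^a_x+(w^a)^2-U/6&=O(N^{-1/2}),\\
w^a_{xx}+2w^aw^a_x&=3\sqrt3A^2+Z_{xx}+2\bar wW_x+2WW_x-\omega W_{xxx}+O(N^{-1/2})=O(N^{-1/2}).
\end{align*}

\subsection{Estimate of the remainder}
We look for a solution $w=w^a+r$ of $\mathcal N_U(w)=0$ and \eqref{bcw}, with $r(0,\cdot)=0$ and $r(t,0)=0$. Given the first condition in \eqref{bcw}, the second reads $w_{xx}-2w^3=-Uw/3$. With $H=(w^a+r)^3-(w^a)^3$, the problem is thus
\begin{equation}\label{rem}
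\left\{\begin{array}{l}
r_t+(1+U)r_x+(r_{xx}-2H+G)_x=0,\\[2pt]
r_x=-2w^ar-r^2+b_1,\qquad r_{xx}-2H=-Ur/3+b_2\qquad\text{at }x=L,
\end{array}\right.
\end{equation}
where $b_1,b_2=O(N^{-1/2})$. The data $G,b_1,b_2$ vanish near $t=0$. By Lemma~\ref{lem:mkdv}, a smooth solution exists as long as it stays bounded in $\B$.

The only large coefficient in \eqref{rem} is $\omega'=O(N^{1/2})$. We compensate it with the weight
\[
\chi=L+x-\omega+\tfrac{2L}3\,\omega Ne^{N\xi}.
\]
It satisfies $\chi=L+x+O(N^{-3/2})$, $\chi_x=1+O(N^{-1/2})$ and $\|\chi_{xx}\|\le C$. Multiplying \eqref{rem} by $2\chi r$ gives
\begin{align*}
\frac d{dt}\int\chi r^2+3\int\chi_xr_x^2\le{}&\int\big(\chi_t+(1+U)\chi_x\big)r^2-\big(1+\tfrac U3\big)(\chi r^2)(t,L)\\
&-2\int\chi_{xx}rr_x-2\int(\chi r)_x(2H-G)\\
&+\big(\chi r_x^2+2\chi_xrr_x-2\chi r(b_2+G)\big)(t,L).
\end{align*}
Up to $O(\|r\|_{L^\infty}^2)$, the first line of the right-hand side equals
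\[
\tfrac{2L}3\,\omega'\Big(\int Ne^{N\xi}r^2-r(t,L)^2\Big)=-\tfrac{4L}3\,\omega'\int e^{N\xi}rr_x .
\]
This is at most $C\|r\|_{L^\infty}\|r_x\|$, because $\|e^{N\xi}\|\le N^{-1/2}$. For the other terms we use the boundary condition on $r_x$ and $|H|\le C(|r|+|r|^3)$. Since $\|r\|_{L^\infty}^2\le2\|r\|\|r_x\|$, the whole right-hand side is at most
\[
(1+C\|r\|^2)\|r_x\|^2+C\|r\|^2+C/N .
\]
Gronwall's lemma and a continuity argument show that, for large $N$, $r$ exists on $[0,T]$ and $\|r\|_\B^2\le C/N$.

By \eqref{miura}, $y=U-6(w_x+w^2)$ is a smooth trajectory of \eqref{K} starting at $\bar y(0)$. Choose $\delta>0$ such that $A,\bar u,\bar v$ vanish on $[T-\delta,T]$. There $w=\bar w+r$, and $\|r(t_N)\|_{H^1}\to0$ for some times $t_N\in[T-\delta,T]$. Hence $\|y(t_N)-\bar y(t_N)\|\to0$. We use null controls after $t_N$, and continuous dependence proves Proposition~\ref{prop:relax}.

\section{Soliton stage: leaving the initial state behind}

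\begin{proposition}\label{prop:soliton}
Let $y_0\in L^2(0,L)$ and $T>0$. There exist $t_1\in(-\min(T,\tau_*),0)$ and $0<s_1<s_2$ with the following property. For every large $k$, there is a wall $X$ for $\tilde q_k$, whose $s$-coordinate at time $t_1$ lies in $[s_1,s_2]$, such that a relaxed trajectory steers $y_0$ to $y[\tilde q_k,X](t_1)$ in a time at most $2T$.
\end{proposition}

The proof uses the local result of Lemma~\ref{lem:local}, which is independent of the other stages.

\subsection{Choice of a background}
During a time $T$, take $u=v=0$ and a smooth $h\le0$ equal to $0$ near the start and to $-1$ at the end. We reach a state $y_*\in C^\infty([0,L])$ with $y_*(L)=0$ and $y_*'(L)=-1$. We relabel this instant as $t_0=-\min(T,\tau_*)$.

The substitution $q=x/(6\tau)+\tau^{-1}R(\sigma,\eta)$, with $\sigma=1/(2\tau^2)$ and $\eta=x/\tau$, turns \eqref{kdv} into
\[
R_\sigma-6(2\sigma)^{-1/2}RR_\eta+R_{\eta\eta\eta}=0 .
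\]
By the energy method \cite{BS75}, this equation is locally well posed in $H^3(\R)$ in both time directions, and it propagates higher Sobolev regularity. Data which differ from the ramp by a function of $C_c^\infty(\R)$ thus generate backgrounds.

Let $\bar q$ be such a background with $\bar q(t_0)=-y_*/6$ on $[0,L]$, and let $\bar X$ be its wall with $\bar X(t_0)=L$. Since $\bar q_x(t_0,L)>0$, this wall is admissible on some interval $[t_0,t_1]$ with $t_1<0$. The trajectory $\bar y=y[\bar q,\bar X]$ starts at $y_*$. Put $t'=(t_0+t_1)/2$. Lemma~\ref{lem:local} gives $\delta>0$ with the following property.
\begin{itemize}
\item[$(*)$] If $\hat y$ is a relaxed trajectory on $[t_0,t']$ with $\|\hat y-\bar y\|_\B\le\delta$, then a relaxed trajectory on $[t_0,t']$ steers $y_*$ to $\hat y(t')$.
\end{itemize}
Now truncate $R$ far away at time $t_1$ and solve backward. We get a background $q^0$ with an admissible wall $X^0$ on $[t_0,t_1]$, such that $X^0(t_0)=L$ and $\|y[q^0,X^0]-\bar y\|_\B\le\delta/2$. Fix $D>\max X^0+1$ so that $q^0(t_1)$ equals the ramp on $[D-L-2,\infty)$.

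\subsection{Matching with the self-similar state}
Take $\lambda=-\kappa^2$ with $\kappa$ large, and write $\tau_1=-t_1$, $\ell_1=\ell(t_1)$. In this subsection all functions are taken at time $t_1$. Let $J^0$ be the function $J$ of the pair $(q^0,-\kappa^2)$, and $J^*$ that of $(q^*,k^2)$. Put $b=6\tau_1(k^2+\kappa^2)$.

On $[D-L-2,\infty)$, the decaying solution for $q^0$ is $\Ai((x+6\tau_1\kappa^2)/\ell_1)$. So Lemma~\ref{lem:airy} shows that, for fixed $\kappa$, $J^*(\cdot+b)\to J^0$ there in $C^\infty_{\rm loc}$ as $k\to\infty$. Let $\chi_0\in C_c^\infty(D-L-1,D+2)$ take values in $[0,1]$ and equal $1$ on $[D-L,D+1]$. For $x\ge D-L-2$, define
\[
J=J^0+\chi_0\,\big(J^*(\cdot+b)-J^0\big),\qquad m=\frac{1+J_x}{2J},\qquad q(t_1)=-\kappa^2+m^2-m_x ,
\]
and keep $q(t_1)=q^0(t_1)$ elsewhere. By \eqref{mJ}, $q(t_1)-q^0(t_1)\in C_c^\infty(\R)$. Its $H^3$ norm is at most $1/\kappa$ as soon as $k$ exceeds some $k(\kappa)$. For large $\kappa$, solving backward gives a background $q$ on $[t_0,t_1]$.

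The function $f=\exp(-\int m)$ is a decaying solution for $(q,-\kappa^2)$, and $(Jf^2)_x=-f^2$. Hence $m$ and $J$ are indeed the functions attached to this pair. Let $\tilde q$ be its transform, normalized by $\beta(t_1,D)=1/8$. Set
\[
s_1=(D+6\tau_1\kappa^2)/\ell_1,\qquad s_2=s_1+1/\ell_1 .
\]
By \eqref{mJ} and \eqref{logI}, $J$ determines $Q$, and it determines $I$ up to a factor. Consequently
\begin{equation}\label{match}
\tilde q(t_1,x)+\kappa^2=\tilde q_k(t_1,x+b)-k^2\qquad\text{for }x\in[D-L,D+1].
\end{equation}

\subsection{Motion of the wall}
Let $X$ be the wall for $\tilde q$ with $X(t_0)=L$. Below, $o(1)$ refers to $\kappa\to\infty$. It is uniform in $k\ge k(\kappa)$, in $t\in[t_0,t_1]$, and for $x$ in bounded sets.

We have $q-q^0\to0$ in $C([t_0,t_1];H^3(\R))$. So $\qx=O(1)$, and $Q\ge\kappa^2-C$ on any fixed right half-line. Lemma~\ref{lem:darboux} first gives $J\le(1+o(1))/(2\kappa)$, and then $m^2=\kappa^2+O(1)$. The integral formula for $J$ now yields $2\kappa J\to1$ and $\mu\to1$. Equations \eqref{slope}--\eqref{ride} become
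\begin{gather}
\partial_x\log I=-2\kappa(1+o(1)),\qquad \partial_t\log I=8\kappa^3(1+o(1)),\label{s1}\\
0\le P\le5\kappa^2I\quad\text{and}\quad\tilde q_x\ge q_x+\beta\kappa^3\qquad\text{where }\beta\le1/8,\label{s2}\\
\frac d{dt}\log I(t,X)=8\kappa^3\big(1-12\beta(1-\beta)+o(1)\big).\label{s3}
\end{gather}
By \eqref{s1}, $I\le e^{-c\kappa^3}$ for $t\le t'$, with $c>0$. Hence $P$ and $P_x$ are $o(1)$ for these times.

The right-hand side of \eqref{s3} exceeds $\kappa^3$ for $\beta\le1/16$ and is negative for $\beta=1/8$. As long as $\beta(t,X)\le1/16$, we thus have $\int I(t,X)\,dt\le\kappa^{-3}$ and $\int P(t,X)\,dt\le5/\kappa$. Gronwall's lemma gives $X=X^0+o(1)$ on this time interval. Since $X^0$ is admissible, \eqref{s2} shows that $X$ is admissible there.

This interval ends before $t_1$, because $\beta(t_1,x)>1/8$ for $x<D$. From then on $\beta(t,X)$ stays in $[1/16,1/8]$. In this range $\dot X>0$, and $X<D+1$ because $\beta(t,D+1)=o(1)$ by \eqref{s1}. So $X$ remains in a fixed bounded set, and $\tilde q_x(t,X)\ge\kappa^3/16-C>0$. Finally $X(t_1)\in[D,D+1]$.

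Thus $\hat y=y[\tilde q,X]$ is a relaxed trajectory on $[t_0,t_1]$, and it converges to $y[q^0,X^0]$ in $\B$ on $[t_0,t']$. Fix $\kappa$ so large that $(*)$ applies. We join $\hat y$ at time $t'$ and follow it until $t_1$. By \eqref{match}, Proposition~\ref{prop:soliton} holds with the wall for $\tilde q_k$ which passes through $X(t_1)+b$ at time $t_1$.

\section{Compression stage, first part: dissolution of the soliton}
In this section and the next, $t_1,s_1,s_2$ and the wall $X$ are those of Proposition~\ref{prop:soliton}. The functions $f,I,P,\dots$ are those which define $\tilde q_k$, and constants do not depend on $k$. Let $t_2$ be the time at which $\Lambda=\Lambda_0$, so that $k^3t_2$ is a constant.

\begin{lemma}\label{lem:dissolve}
For large $k$, the wall $X$ exists and is admissible on $[t_1,t_2]$. On this interval its $s$-coordinate satisfies $-s_0\le s\le C$, and $g(t):=I(t,6\tau k^2)\le C\ell^2$.
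\end{lemma}

\begin{proof}
We begin with $g$, which is the value of $I$ at $s=0$. There $Q>0$, and $\ell^3\langle q^*_x\rangle\ge1-C\Lambda^{-3/2}$ by Lemma~\ref{lem:profile}. So \eqref{logI} and \eqref{mJ} give
\[
\frac d{dt}\log g=\frac{2Q-4m^2}J\le-4\langle q^*_x\rangle\le(1-C\Lambda^{-3/2})\frac d{dt}\log\Lambda .
\]
Moreover $g(t_1)$ is bounded in $k$, by the normalization of $f$ and Lemma~\ref{lem:airy}. Integrating, we get $g\le C\Lambda(t)/\Lambda(t_1)\le C\ell^2$.

In the variable $s$, the equation of the wall reads
\begin{equation}\label{sdot}
\ell^3\dot s=-4s-6Y(s+\Lambda)+12\ell^2P-\ell^2 .
\end{equation}
The wall starts in the region $\{s\ge-s_0,\ \beta\le1/8\}$, where \eqref{zone} holds and $P\ge0$. It cannot leave this region. Indeed, at $s=-s_0$ the right-hand side of \eqref{sdot} is at least $s_0$. At $\beta=1/8$ we have
\[
\mu^2-12\beta(\mu-\beta)+J^2=\mu^2-\tfrac32\mu+\tfrac3{16}+J^2\le-\tfrac5{16}+\tfrac14<0,
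\]
so $\beta$ decreases by \eqref{ride}. In this region, \eqref{slope} gives $\ell^3\partial_x\tilde q_k\ge\frac34-\frac12>0$. Hence the wall is admissible.

It remains to bound $s$ from above. For $s\ge0$ we have $\beta\le g$ and $1/J\le3m$, while $\ell^2m^2\le s+C$ by \eqref{mJ}. Therefore $\ell^2P\le Cg\,(s+1)$, and \eqref{sdot} gives $\dot s\le C\ell^{-1}(s+1)$. We conclude because $\ell^{-1}$ is integrable on $(t_1,0)$.
\end{proof}

\section{Compression stage, second part: collapse of the ramp}
\subsection{Reaching the flat region}

\begin{lemma}\label{lem:collapse}
For large $k$, there is $t_3\in(t_2,0)$ such that $X$ exists and is admissible on $[t_2,t_3]$. For $t\in[t_2,t_3]$ and $x\le X(t)$,
\begin{equation}\label{late}
|X(t)|\le C/k,\qquad q^*\le Ck^2,\qquad q^*_x\le Ck^3,\qquad f_x^2+k^2f^2\le Ck .
\end{equation}
Moreover $q^*(t_3,x)\le C$ for $x\le X(t_3)$.
\end{lemma}

\begin{proof}
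We use the variables $\un t=k^3t$ and $\un x=kx$, in which $q^*(t,x)=k^2q^*(\un t,\un x)$ and the initial time $\un t_2$ is fixed. Fix one decaying solution $\un f$ for the pair $(q^*,1)$, with its integral $\un I$. By uniqueness, there is $\varepsilon>0$ such that
\[
I(t,x)=\varepsilon\,\un I(\un t,\un x),\qquad f(t,x)^2=\varepsilon k\,\un f(\un t,\un x)^2 .
\]
The bound on $g(t_2)$ gives $\varepsilon\le Ck^{-2}$. The rescaled wall $\un X=kX$ starts in a fixed compact interval and solves
\begin{equation}\label{resc}
\dot{\un X}=-6q^*(\un t,\un X)+12\un P(\un t,\un X)-k^{-2},\qquad \un P=\partial_{\un x}^2\log(1+\varepsilon\un I).
\end{equation}
The pair $(\un f,\un f_{\un x})$ solves a linear differential system in time, with coefficients smooth on $\Omega$. Hence $\un f$ extends smoothly to $\Omega$, and so does $\un I\ge0$ by \eqref{cons}. On compact subsets of $\Omega$, \eqref{resc} is thus an $O(k^{-2})$ perturbation of the equation in the last point of Lemma~\ref{lem:profile}. It follows that, for large $k$, the graph of $\un X$ over $[\un t_2,0]$ lies in a fixed compact set $\mathcal K\subset\Omega$.

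On $\mathcal K$ we have $2|\un P_{\un x}|\le C_0k^{-2}$. The quantity $q^*_x(\un t,\un X)$ is bounded below by a positive constant at $\un t_2$, and it vanishes at $\un t=0$. Let $\un t_3$ be the first time at which it equals $2C_0k^{-2}$. The wall is admissible up to this time.

On $\mathcal K$, both $\ell$ and $x/\ell$ are bounded above. So Lemma~\ref{lem:profile} gives $q^*\le Cq^*_x$ there, and $q^*(\un t_3,\un X)\le Ck^{-2}$. As $q^*$ increases with $x$, this proves the last assertion. By the decay of $V$, the functions $q^*$, $q^*_x$ and $\int_{-\infty}^xq^*$ are bounded on $\mathcal K$ and to its left. Gronwall's lemma for $\un f''+\un f=q^*\un f$ bounds $\un f$ and $\un f_{\un x}$ on the same set. Scaling back gives \eqref{late}.
\end{proof}

Put $t_4=-L/k^2$, so that $t_1<t_4<t_2$ for large $k$. The next lemma bounds the oscillations left by the soliton.

\begin{lemma}\label{lem:radiation}
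For $t\in[t_4,t_3]$ and $x\le X(t)$, we have $|P_x|\le Ck$. If in addition $t\ge t_2$ or $|Q|\ge k^2/2$, then $|P|\le C$ and $0\le\phi\le C/k$.
\end{lemma}

\begin{proof}
By \eqref{cons}, $f_x^2-Qf^2$ is nonincreasing in $x$. Its limit at $-\infty$ is that of $f_x^2+k^2f^2$, and this limit does not depend on $t$. Indeed, for fixed $k$, the equations $\mathcal Lf=\mathcal Df=0$ give $\partial_t\log(f_x^2+k^2f^2)=O(|q^*|+|q^*_x|+|q^*_{xx}|)$ as $x\to-\infty$. So \eqref{late} implies $f_x^2-Qf^2\le Ck$ everywhere.

Let $t\in[t_4,t_2]$. For $s\le-s_0$ we have $-Q\ge\frac23s_0\ell^{-2}$, hence $f_x^2+(|Q|+\ell^{-2})f^2\le Ck$. Between $s=-s_0$ and the wall, the distance is $O(\ell)$ and $Q=O(\ell^{-2})$. The equation $f_{xx}=Qf$ therefore extends this bound up to the wall. Here $\ell^{-2}\ge ck^{4/3}$. Together with \eqref{late}, this gives
\[
f_x^2+(|Q|+k^{4/3})f^2\le Ck\qquad\text{for }t\in[t_4,t_3],\ x\le X(t).
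\]
For $F=f^2$, we deduce $F\le Ck^{-1/3}$, $|F_x|\le Ck^{1/3}$ and $|F_{xx}|\le Ck$. Under either additional assumption, $F\le C/k$ and $|F_x|\le C$. The lemma now follows from
\[
\phi\le F,\qquad |P|\le|F_x|+F^2,\qquad |P_x|\le|F_{xx}|+3F|F_x|+2F^3.\qedhere
\]
\end{proof}

\subsection{Insertion of the target}

\begin{proposition}\label{prop:weak}
Let $y_1\in C_c^\infty(0,L)$. For large $k$, there is a relaxed trajectory $y_k$ on $[t_1,t_3]$ which starts at $y[\tilde q_k,X](t_1)$. Along a sequence $k\to\infty$, it satisfies $y_k(t_3)\rightharpoonup y_1+c$ weakly in $L^2(0,L)$, for some constant $c$.
\end{proposition}

\begin{proof}
Let $\hat y=y[\tilde q_k,X]$, which is relaxed on $[t_1,t_3]$. At time $t_3$ we have
\[
\hat y(t_3,x)=c_k-6(q^*+2\phi_x)(t_3,X+x-L),\qquad c_k=6\tilde q_k(t_3,X).
\]
By Lemmas~\ref{lem:collapse} and~\ref{lem:radiation}, each of the three terms is uniformly bounded. The term $q^*$ tends to $0$ pointwise for $x<L$, since $t_3\to0$ and $X(t_3)\to0$. The term $\phi_x$ tends to $0$ weakly, since $\phi\le C/k$. So $\hat y(t_3)\rightharpoonup c$ along a sequence. This settles the case $y_1=0$.

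In general, extend $y_1$ by zero and put $z(t,x)=y_1(x+X(t))$. Since $X(t_4)=6L+o(1)$, $z(t_4,\cdot)$ vanishes on $[0,L]$. Since $X\ge-C/k$, $z$ vanishes near $x=L$. We take $y_k=\hat y$ before $t_4$ and $y_k=\hat y+z+r$ afterwards, where $r(t_4)=0$ and
\[
r_t+r_x+r_{xxx}+\big((\hat y+z)r\big)_x+rr_x=S,\qquad r(t,0)=r(t,L)=r_x(t,L)=0 .
\]
Here $S=6(\tilde q_kz)_x-zz_x-z_{xxx}$, with $\tilde q_k$ evaluated at $(t,X+x-L)$. By the equation of the wall, $y_k$ solves \eqref{Kh} with the same $u$ and $h$ as $\hat y$.

On the support of $z$, the point $X+x-L$ stays in a compact subset of $(-L,0)$. There $q^*$ and $q^*_x$ tend to $0$ uniformly, so $|Q|\ge k^2/2$. Lemma~\ref{lem:radiation} gives $\|S\|\le Ck$, and thus $\int_{t_4}^{t_3}\|S\|\,dt\le C/k$. Next,
\[
\frac d{dt}\|r\|^2\le-\int(\hat y+z)_x\,r^2+2\|S\|\|r\|,\qquad -(\hat y+z)_x\le6q^*_x+Ck .
\]
On $[t_4,t_2]$ we use $6q^*_x\le1/\tau$, which follows from $V'<1$. On $[t_2,t_3]$ we use \eqref{late}. The time integral of the resulting bound on $-(\hat y+z)_x$ is at most $\log k+C$. Hence $r$ exists up to $t_3$, and $\|r(t_3)\|\le Ck^{1/2}\cdot k^{-1}\to0$.
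\end{proof}

\section{Passive stage: exit of the oscillations}

\begin{proposition}\label{prop:approx}
Let $y_0,y_1\in L^2(0,L)$ and $T,\eta>0$. There is a trajectory of \eqref{K} on some interval $[0,T']$, with $T'\le T$ and $u\in C_c^\infty(0,T')$, such that $y(0)=y_0$ and $\|y(T')-y_1\|<\eta$.
\end{proposition}

\begin{proof}
We may assume $y_1\in C_c^\infty(0,L)$. By Proposition~\ref{prop:relax}, it suffices to find a relaxed trajectory. Propositions~\ref{prop:soliton} and~\ref{prop:weak}, used with $T/4$, give relaxed trajectories from $y_0$ to states $y^n_0\rightharpoonup y_1+c$, in times at most $3T/4$.

We then apply $v=h=0$ and $u=-c/\delta$ during a time $\delta\le T/4$. Let $y^n$ and $y^\infty$ be the solutions starting at $y_0^n$ and at $y_1+c$. As $\delta\to0$, $y^\infty$ stays bounded in $\B$. In Duhamel's formula, the nonlinear term is then $O(\delta^{1/4})$ by \eqref{bilin}, and the contribution of $u$ tends to $-c$. So we can fix $\delta$ with $\|y^\infty(\delta)-y_1\|<\eta$.

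The sequence $y^n$ is bounded in $\B$, and $y^n_t$ is bounded in $L^2(0,\delta;H^{-2})$. By the Aubin--Lions lemma, a subsequence converges strongly in $L^2((0,\delta)\times(0,L))$, and $y^ny^n_x$ converges weakly in $L^{4/3}(0,\delta;L^2)$. By uniqueness the limit is $y^\infty$. Along a further subsequence, $y^n(t)\to y^\infty(t)$ in $L^2$ for almost every $t$, hence for $t=\delta$ by continuous dependence.
\end{proof}

\section{Local stage: exact controllability to trajectories}
The following lemma is proved in \cite{GG08,CPR15} for trajectories with zero controls. We recall the argument, since we need arbitrary controls and a uniform radius.

\begin{lemma}\label{lem:local}
For all $T,R>0$ there is $\delta>0$ with the following property. Let $\hat y$ be a trajectory of \eqref{Kh} on $[0,T]$ with $\|\hat y\|_\B\le R$, and let $\|y_0-\hat y(0)\|\le\delta$. Then a trajectory with the same $u$ and $h$ as $\hat y$ steers $y_0$ to $\hat y(T)$.
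\end{lemma}

\begin{proof}
We work on $(-L,L)$. Extend $\hat y$ evenly, and extend $r_0=y_0-\hat y(0)$ by zero. Let $\mathcal O=(-2L/3,-L/3)$ and consider
\begin{equation}\label{linloc}
r_t+(ar)_x+r_{xxx}=\mathbf 1_{\mathcal O}G,\qquad r(t,\pm L)=r_x(t,L)=0,\qquad r(0)=r_0 .
\end{equation}
By \cite[Section 3.1]{CPR15}, for every $a\in\B$ there is $G$ such that $r(T)=0$ and $\|G\|_{L^2}\le C_1\|r_0\|$. The constant $C_1$ depends only on $T$, $L$ and a bound on $\|a\|_\B$. Mollifying $a$ in time and passing to the weak limit extends this to $a\in L^\infty(L^2)\cap L^2(H^1)$.

Let $\mathcal C$ be the unit ball of this last space. It is closed and convex in $L^2_{t,x}$. To $\rho\in\mathcal C$ we associate the set of solutions of \eqref{linloc} with $a=1+\hat y+\rho/2$, $\|G\|_{L^2}\le C_1\delta$ and $r(T)=0$. This set is nonempty and convex. For small $\delta$, it lies in a fixed compact subset of $\mathcal C$, by the energy estimate and the Aubin--Lions lemma. The graph of this map is closed, so Kakutani's theorem gives a fixed point $r$. By \eqref{linest} and \eqref{bilin}, $r\in\B$ and $r(\cdot,0)\in H^{1/3}(0,T)$. The restriction of $\hat y+r$ to $(0,L)$ is the required trajectory.
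\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main} and Corollary~\ref{cor:exact}]
For the first point, we reach a small neighborhood of $0$ in a time at most $T/2$ by Proposition~\ref{prop:approx}. We then apply Lemma~\ref{lem:local} with $\hat y=0$ during a time $T/2$, and stay at rest.

For the second point, we reach $0$ at time $T/2$. Proposition~\ref{prop:approx} gives a trajectory from $0$ to any neighborhood of the target, of duration $T'\le T/2$. We wait at rest and start it at time $T-T'$.

Now let $\hat y$ be any trajectory of \eqref{Kh}. By the second point, we can come arbitrarily close to $\hat y(T/2)$ at time $T/2$. Lemma~\ref{lem:local} then leads to $\hat y(T)$, with the same $h$ as $\hat y$. This proves the third point. For the corollary, take $\hat y(t,x)=y^1(T-t,L-x)$, where $y^1$ is the uncontrolled solution starting at $y_1$. It is a trajectory of \eqref{Kh}, because $y^1_x(\cdot,0)\in L^2(0,T)$, provided we read the initial state of $y^1$ in the reflected variable, that is $y^1(0,x)=y_1(L-x)$. Then $\hat y(T)=y_1$.
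\end{proof}

\section{Necessity of the interior control}
We prove Theorem~\ref{th:neg}. For $y\in L^2(0,L)$, define $\psi$ and $E(y)$ by
\[
\psi''+\Big(\frac14+\frac y6\Big)\psi=0,\quad\psi(L)=0,\quad\psi'(L)=1,\qquad E(y)=\int_0^Lx^4\psi^2\,dx .
\]
The functional $E$ is continuous on $L^2(0,L)$. We claim that every trajectory of \eqref{K} with $u=0$ satisfies
\begin{equation}\label{growth}
E(y(T))\le E(y_0)+4L^4T .
\end{equation}
By density we may take $v\in C_c^\infty(0,T)$, so that $y$ is smooth for $t>0$. The function $q=-(1+y)/6$ solves \eqref{kdv}, and $\mathcal L\psi=0$ for $\lambda=1/12$. For this value, $2q+4\lambda=-y/3$. Since $y=y_x=0$ at $x=L$, both $\mathcal D\psi$ and $(\mathcal D\psi)_x$ vanish there. By \eqref{lax}, $\mathcal D\psi=0$ everywhere. So \eqref{cons} can be written as
\[
(\psi^2)_t=\big(6\psi_x^2+\tfrac12\psi^2-(\psi^2)_{xx}\big)_x .
\]
We multiply by $x^4$ and integrate by parts:
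\[
\frac d{dt}E(y)=4L^4-2\int_0^Lx^3\psi^2-24\int_0^Lx\,(x\psi_x+\psi)^2\le4L^4 .
\]
This proves \eqref{growth}. For $y=0$ we have $\psi=2\sin((x-L)/2)$, so $E(0)=4L^4T_L$. For $y=M$ we have $\psi^2\le6/M$, so $E(M)\le6L^5/(5M)$. Under the assumptions of the theorem, $E(M)+4L^4T<E(0)$, and the conclusion follows.

\section{Conclusion and open problems}
System \eqref{K} is small-time globally null controllable, as is its Burgers counterpart, and the force $u$ is needed for this. Three questions remain open here.

\paragraph{} Can $v$ be removed, so that $u$ is the only control? We use $v$ at almost every stage, in particular to let the soliton and the ramp enter the interval.

\paragraph{} Can $u$ be replaced by the right Dirichlet control, with $y_x(t,L)=0$? The proof of \eqref{growth} uses both conditions at $x=L$, so it gives no obstruction in this setting.

\paragraph{} Does Theorem~\ref{th:main} hold for non-integrable equations, such as $y_t+y_{xxx}+y^ny_x=u(t)$ with $n\ge3$? Neither the Miura map nor the Darboux transformation is then available.

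\appendix
\section{Well-posedness and regularity}\label{ap:wp}
For $G\in L^1(0,T;L^2)$, the problem $r_t+r_x+r_{xxx}=G$, with the boundary conditions of \eqref{Kh} and $r(0)\in L^2$, has a unique solution in $\B$. It satisfies
\begin{equation}\label{linest}
\|r\|_\B+\sup_x\big(\|r(\cdot,x)\|_{H^{1/3}}+\|r_x(\cdot,x)\|_{L^2}\big)\le C\big(\|r(0)\|+\|v\|_{H^{1/3}}+\|h\|_{L^2}+\|G\|_{L^1(L^2)}\big),
\end{equation}
see \cite{BSZ03} and \cite[Section 4]{CKN}. For $T\le1$, the embedding $\B\subset L^4(0,T;L^\infty)$ gives
\begin{equation}\label{bilin}
\|(ab)_x\|_{L^1(L^2)}\le T^{1/4}\|(ab)_x\|_{L^{4/3}(L^2)}\le CT^{1/4}\|a\|_\B\|b\|_\B .
\end{equation}
The following consequences are classical \cite{BSZ03}.
\begin{itemize}
\item Trajectories of \eqref{Kh} are unique. The data $(y_0,u,v,h)\in L^2\times L^1\times H^{1/3}\times L^2$ for which a solution exists on $[0,T]$ form an open set, and the solution depends continuously on them.
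\item If $v=0$, the multipliers $y$ and $xy$ give global existence, with a bound in $\B$.
\item If $u,v,h$ are smooth and vanish near $t=0$, the trajectory is smooth on $(0,T]\times[0,L]$. Indeed, compatible data in $H^j$ give a solution in $L^2(0,T;H^{j+1})$, and one restarts at almost every time.
\end{itemize}
Since $1/3<1/2$, the space $H^{1/3}$ is stable under concatenation, and $C_c^\infty(0,T)$ is dense in it.

Problem \eqref{rem} is covered by the next lemma.

\begin{lemma}\label{lem:mkdv}
Let $\Phi(t,x,r)$, $\Phi_1(t,r)$ and $\Phi_2(t,r)$ be polynomials in $r$ of degrees at most $3$, $2$ and $3$, with smooth coefficients. Assume that they vanish at $r=0$ for $t$ near $0$. The problem
\[
r_t+r_{xxx}+\Phi(t,x,r)_x=0,\quad r(0,\cdot)=0,\quad r(t,0)=0,\quad (r_x,r_{xx})=(\Phi_1,\Phi_2)(t,r)\ \text{at }x=L
\]
has a maximal smooth solution, which can be continued as long as its norm in $\B$ is bounded.
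\end{lemma}

\begin{proof}
Consider first the linear problem, where $\Phi,\Phi_1,\Phi_2$ are replaced by given functions $G,h_1,h_2$. These boundary conditions are those of \cite{CG01}, and the homogeneous problem generates a contraction semigroup. The multiplier $(L+x)r$ gives
\[
\frac d{dt}\int(L+x)r^2+\|r_x\|^2\le C\Big(\|G\|^2+h_1^2+|r(t,L)|\big(|h_2|+|G(t,L)|\big)\Big).
\]
Applied to $r$ and $r_t$, this estimate gives local existence for compatible $H^3$ data, by contraction in the space $\{r: r,r_t\in\B\}$.

Each derivative $\partial_t^jr$ solves a linear problem of the same type, with sources made of lower derivatives. Its coefficients satisfy $|\partial_r\Phi|+|\partial_r\Phi_1|^2+|\partial_r\Phi_2|\le Ca$, where $a=1+\|r\|_{L^\infty}^2$. Using $\|\cdot\|_{L^\infty}^2\le2\|\cdot\|\,\|\partial_x\cdot\|$, the estimate above gives a Gronwall factor $\exp(C\int a^2dt)$. This factor is controlled by $\|r\|_\B$. By induction on $j$, justified with difference quotients, all time derivatives stay bounded in $\B$. The equation then bounds all space derivatives.
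\end{proof}

\end{document}
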